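# The structure of groups interpretable in algebraically closed valued fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a structure theorem for all groups interpretable in an algebraically closed valued field, in every characteristic. Each is built from a limit stably dominated group, a group internal to the value group $\Gamma$, and a semisimple algebraic group. We deduce that every interpretable group $G$ has a definable limit stably dominated subgroup $H$ with $H\backslash G/H$ internal to $\Gamma$. This solves, for ACVF, a problem of Hrushovski and Rideau-Kikuchi. We also determine the definably amenable and the definably simple interpretable groups.

## 1. Introduction

Let $(K,v)$ be a monster model of ACVF, of arbitrary characteristic and residue characteristic. Write $\mathcal O$, $\mathfrak m$, $k$, $\Gamma$ for its valuation ring, maximal ideal, residue field and value group. *Definable* means definable with parameters in $K^{eq}$.

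Stable domination was introduced by Haskell, Hrushovski and Macpherson [HHM2]. Simon and Vicaría [SV] proved its descent theorem in full generality, answering a foundational question of Hrushovski and Rideau-Kikuchi [HR]. The aim of [HR] is to use stable domination to describe definable groups.

Call a definable group *limit stably dominated* if it is the union of a definable, upward directed family of definable connected stably dominated subgroups. Examples are $\mathrm{SL}_n(\mathcal O)$, $(K,+)$ and $(\mathfrak m,+)$. By [HR, Theorem 1.8], every definable abelian group has a limit stably dominated subgroup with $\Gamma$-internal quotient. For non-abelian groups, [HR] propose as "the optimal conjecture" a positive answer to the following.

**Problem** [HR, Problem 1.9]. Does every definable group $G$ have a limit stably dominated definable subgroup $H$ with $H\backslash G/H$ internal to $\Gamma$?

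They pose it for a class of metastable theories whose motivating example is ACVF. We solve it for ACVF; we do not settle the axiomatic version.

**Theorem A.** Let $G$ be a definable group. There are definable normal subgroups $R\le A$ of $G$ and an adjoint semisimple algebraic group $S$, possibly trivial, such that:

1. $R$ is limit stably dominated;
2. $A/R$ is $\Gamma$-internal;
3. $G/A$ is definably isomorphic to a group between $S(K)$ and its finite extension $\mathrm{Aut}(S)(K)$.

**Theorem B.** Every definable group $G$ has a definable limit stably dominated subgroup $H$ such that $H\backslash G/H$ is $\Gamma$-internal.

**Corollary C.** A definable group is definably amenable if and only if it has a definable normal limit stably dominated subgroup with $\Gamma$-internal quotient.

**Corollary D.** An infinite, non-abelian, definably simple definable group is definably isomorphic to the group of points of a simple algebraic group over $K$ or over $k$.

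**Previous results.** Besides abelian groups, [HR] treats groups that are already stably dominated. Halevi, Hasson and Peterzil [HHP] describe interpretable groups without infinite definable abelian normal subgroups; for ACVF they require residue characteristic $0$. Gismatullin, Halupczok and Macpherson [GHM] classify definably simple groups in the field sort of 1-h-minimal fields. For ACVF of positive characteristic they assume that the group is a subgroup of a linear algebraic group. Our results need no hypothesis on the group, its sort or the characteristic.

**Method.** Call a group *tame* if every stably dominated type on it generates a stably dominated group (§3). Tameness is closed under extensions, and it implies the conclusion of the abelian theorem (§4). The main step is that the purely imaginary part of any group is tame (§5). We prove this by a continuous induction on the radius of balls in the space of lattices. What remains is linearized by an action on jets (§6).

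Several ideas have precedents. The weight and maximal dimension arguments adapt the abelian case in [HR]. Lemma 5.2 borrows two devices from [SV]: covering finite subsets by members of one definable family, and passing to codes of graphs. Its conclusion is analogous to the treatment of $K/\mathcal O$ in [HHP].

## 2. Preliminaries

Unless otherwise specified, $M$ is a small model over which the objects under discussion are defined. Put $k(B)=k\cap\operatorname{dcl}(B)$. Let $\widehat X$ be the set of global stably dominated types on a definable set $X$. We write $p\vdash X$ if $p$ concentrates on $X$. The *Gauss type* $\mathfrak g_n\in\widehat{\mathcal O^n}$ says that the residues of the coordinates are algebraically independent.

We use the following known facts.

**(F1)** [HHM1, in particular Lemma 2.6.2]. Every definable set embeds definably in a product of the *geometric sorts* $K$, $S_n$, $T_n$. Here $S_n$ is the set of $\mathcal O$-lattices $\Lambda\subset K^n$, and $T_n=\bigsqcup_\Lambda\Lambda/\mathfrak m\Lambda$. The sorts $k$ and $\Gamma$ are stably embedded and pure. A definable set is stable if and only if it is $k$-internal, and stable subsets of $K^n\times S_m$ are finite. In particular, stable groups are definably isomorphic to algebraic groups over $k$.

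**(F2)** [HHM2; SV]. A stably dominated type is definable and generically stable. It is stably dominated over any set over which it is defined, and is the unique invariant extension of its restriction to that set. Definable functions to $\Gamma$ are constant on it. Stable domination is preserved by pushforward, by the commutative product $\otimes$, and by algebraic closure, and it is transitive in towers. If $a\models p|M$ and $B\supseteq M$, then $a\models p|B$ if and only if $k(Ma)$ and $k(B)$ are algebraically independent over $k(M)$.

We use generic stability in its uniform form: for each $\varphi(x,y)$ there is $n$ such that every instance of $\varphi$ in $p$ fails on at most $n$ terms of any Morley sequence of $p$ over $M$.

**(F3)** [HL, §3.1]. The set $\widehat X$ is strict pro-definable, and pushforward and $\otimes$ are pro-definable. Thus compactness applies to $\widehat X$. Also, quantifying over $p\in\widehat X$ in a condition involving finitely many $\varphi$-definitions of $p$ gives a definable condition.

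**(F4)** [HL, §2.8]. A $B$-definable set $X$ is $\Gamma$-internal if and only if every type in $\widehat X$ is realized. In that case $X\subseteq\operatorname{acl}(B\cup\Gamma)$.

For a definable group $G$ and $p,q\in\widehat G$, let $pq$ be the image of $p\otimes q$ under multiplication, and $p^{-1}$ the image of $p$ under inversion. Elements of $G$ are identified with realized types. The group $\operatorname{Stab}(p)=\{g:gp=p\}$ is an intersection of $M$-definable subgroups.

Call $e\in\widehat G$ a *group generic* if $e\vdash\operatorname{Stab}(e)$. Then $H=\operatorname{Stab}(e)$ is a *connected stably dominated subgroup*. The type $e=e_H$ is determined by $H$, and $e^{-1}=e$. Put $\dim H=\operatorname{trdeg}(k(Ma)/k(M))$, where $a\models e|M$.

**(F5)** [HR, §4]. For such $H$ there is a definable homomorphism $\theta$ from a definable group containing $H$ to a connected algebraic group $\bar H$ over $k$, with $\theta(H)=\bar H$ and $\dim\bar H=\dim H$.

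In [HR] the target is pro-definable; take a definable quotient of maximal dimension and extend the homomorphism by compactness. We call any $\theta$ as in (F5) *dominating*. It has the following property:

$(\dagger)$ If $u\in\widehat G$ concentrates on $H$ and $\theta_*u$ is generic in $\bar H$, then $u=e_H$. In particular, a connected stably dominated subgroup of $H$ that maps onto $\bar H$ equals $H$.

Indeed, let $(x,y)\models (u\otimes e_H)|M$. Then $y$ and $xy$ realize $e_H|M$ and have independent images under $\theta$. By (F2) they are independent, so $x=(xy)y^{-1}$ realizes $e_H|M$.

**Lemma 2.1.**

(a) A definable surjection $X\to Y$ induces a surjection $\widehat X\to\widehat Y$.

(b) If $p\in\widehat X$ and $q\in\widehat Y$ have the same image under definable maps to $Z$, then some stably dominated type on $X\times_ZY$ has marginals $p$ and $q$.

*Proof.* (a) (Compare [HL, Lemma 4.2.6].) Let $q\in\widehat Y$ and $y\models q|M$. The bases of a lattice form a $\mathrm{GL}_n(\mathcal O)$-torsor, whose generic type is stably dominated. Successively choose generic bases of the lattices occurring in $y$. Let $M_1$ be the model generated over $M$ by these bases and the field coordinates of $y$.

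Then $y\in\operatorname{dcl}(M_1\alpha)$ for a tuple $\alpha$ in $k$. Lift a transcendence basis of $\alpha$ over $k(M_1)$ to a realization $b$ of a Gauss type. The model $\operatorname{acl}(M_1b)$ contains $y$, hence a preimage of $y$. Its type over $M$ is stably dominated by (F2).

(b) Take $a\models p|M$ and $b\models q|M$ with the same image. Let $Y'\in q|M$, and let $f:Y'\to k^n$ be $M$-definable. The type of $(a,f(b))$ over $M$ is stably dominated. By (a), it lifts to a stably dominated type on $X\times_ZY'$ with marginals $p$ and $q'$, where $f_*q'=f_*q$. By (F3), one type does this for all $Y'$ and $f$ simultaneously. Then $q'=q$ by (F2). ∎

**Lemma 2.2.** If $B$ is a subset of the geometric sorts, then $\operatorname{acl}(B)\cap K$ is the algebraic closure of the field generated by $B\cap K$.

*Proof.* In the completion of a countable model of rank one, $S_n$ and $T_n$ are countable, whereas balls in the field are uncountable. So the image in $K$ of a product of these sorts under a definable finite-valued correspondence contains no ball. This transfers to all models, and a definable subset of $K$ containing no ball is finite. ∎

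Thus the transcendence degree of the field coordinates gives an additive dimension $\dim_K$, invariant under definable bijections. A definable set is *purely imaginary* if its $\dim_K$ is $0$.

## 3. The group generated by a type

Fix a definable group $G$, and $d\ge1$ such that $G$ is a definable image of a subset of $K^d$. Then $\operatorname{trdeg}(k(Mg)/k(M))\le d$ for all $g\in G$.

**Lemma 3.1.** If $q\in\widehat G$ concentrates on each member of a definable family of subgroups, then it concentrates on their intersection.

*Proof.* Otherwise each term $a_i$ of a Morley sequence of $q$ over $M$ lies outside some member $L_i$. Since ACVF is NIP, the Baldwin–Saxl lemma shows that $L_1\cap\dots\cap L_n$ is an intersection of boundedly many members. It is therefore an instance of a fixed formula, belongs to $q$, and omits $a_1,\dots,a_n$. For large $n$ this contradicts generic stability. ∎

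A type $p\in\widehat G$ concentrates on a left coset of a definable subgroup $L$ if and only if $p^{-1}p\vdash L$. Let $\langle p\rangle$ be the intersection of all such $L$. By Lemma 3.1 it is an intersection of $M$-definable such subgroups. So all realizations of $p|M$ lie in one left coset of $\langle p\rangle$. Clearly $\langle gph\rangle=h^{-1}\langle p\rangle h$ and $\langle e_H\rangle=H$.

Let $q_i=p_i^{-1}p_i$. If $q_1\cdots q_n$ concentrates on a left coset of $L$, then so does $p_n$, as one sees by fixing the other factors. Hence $q_n\vdash L$, and inductively every $q_i\vdash L$. Therefore
$$\langle p_1,\dots,p_n\rangle:=\langle q_1\cdots q_n\rangle$$
is the intersection of the definable subgroups containing all the $\langle p_i\rangle$. In particular, $\langle(p^{-1}p)^n\rangle=\langle p\rangle$ for $n\ge1$.

**Definition.** A type $p\in\widehat G$ is *tame* if $\langle p\rangle$ is a connected stably dominated subgroup. The group $G$ is *tame* if every $p\in\widehat G$ is tame.

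Translates of tame types, and definable subgroups of tame groups, are tame.

**Lemma 3.2.** Put $e=(p^{-1}p)^d$. The following are equivalent:

1. $p$ is tame;
2. $e$ is a group generic;
3. $e\otimes e$ is invariant under $(x,y)\mapsto(x,xy)$.

In that case $e$ is the generic of $\langle p\rangle$.

*Proof.* Both (2) and (3) say that $ae=e$ for $a\models e|M$. They imply (1) because $\langle p\rangle=\langle e\rangle$.

Assume (1). Let $H=\langle p\rangle$, with dominating homomorphism $\theta$, and translate $p$ into $H$. Let $V$ be the irreducible variety with generic type $\theta_*p$. The closures of the sets $(V^{-1}V)^n$ are irreducible and increasing. By $n=d$ they stabilize at a closed subgroup $L\le\bar H$, whose generic is $\theta_*e$. Since $p^{-1}p\vdash\theta^{-1}(L)$, we have $L=\bar H$. Now apply $(\dagger)$. ∎

**Lemma 3.3.** Let $p_1,\dots,p_n\in\widehat G$ with $n>d$. There is $i$ such that
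$$p_1\cdots p_n=p_1\cdots p_{i-1}\,a\,p_{i+1}\cdots p_n\qquad\text{for all }a\models p_i|M.$$
Consequently, $p_1\cdots p_n$ is a product of at most $d$ two-sided translates of the $p_j$.

*Proof.* Take independent $a_j\models p_j|M$, and let $s=a_1\cdots a_n$. The fields $k(Ma_j)$ are independent over $k(M)$, and $k(Ms)$ has transcendence degree at most $d$. So some $k(Ma_i)$ is independent from $k(Ms)$. For $a=a_i$, the element $s$ then realizes both types over $Ma_i$, and they are equal by (F2). Apply automorphisms over $M$ to get all $a$. For the last assertion, absorb $a$ into a neighbouring factor, enlarge $M$, and repeat. ∎

**Proposition 3.4.** Groups that are $\Gamma$-internal, stable or abelian are tame. If $N\trianglelefteq G$ is definable and both $N$ and $G/N$ are tame, then $G$ is tame.

*Proof.* The $\Gamma$-internal case follows from (F4), and the stable case from the argument with $(V^{-1}V)^n$ above. If $G$ is abelian, Lemma 3.3 gives $e:=(p^{-1}p)^d=au$ for a fixed type $u$ and all realizations $a$ of one of $p|M$, $p^{-1}|M$. So $p^{-1}p$, and hence $e$, concentrates on $\operatorname{Stab}(e)$.

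For extensions, let $p\in\widehat G$ and $q=(p^{-1}p)^d$. The image $\bar q$ of $q$ in $G/N$ is a group generic. So the maps $(a,b)\mapsto(a,\bar a\bar b)$ and $(a,c)\mapsto(a,\bar c)$ both send $q\otimes q$ to $q\otimes\bar q$. Lemma 2.1(b) gives a stably dominated type of triples $(a,b,c)$ with
$$(a,b)\models q\otimes q,\qquad(a,c)\models q\otimes q,\qquad c^{-1}ab\in N.$$
Let $u$ be the type of $c^{-1}ab$. Since $N$ is tame, $B=\langle u\rangle$ is connected stably dominated. We have $u\vdash nB$ for some $n\in N$, and $B\le\langle p\rangle$.

Put $r=qe_B$. From $abB=cnB$ we get $ar=qne_B$ for every $a\models q|M$. The right side does not depend on $a$, so $q^{-1}q\vdash\operatorname{Stab}(r)$. Hence
$$\langle p\rangle=\langle q\rangle\le\operatorname{Stab}(r).$$

Let $u'\in\widehat N$ be the type of $x\beta x^{-1}$ for $(x,\beta)\models r\otimes e_B$. Then $B'=\langle u'\rangle$ is a connected stably dominated subgroup of $\langle p\rangle$. Conjugation by $\operatorname{Stab}(r)$ fixes $u'$, so $\langle p\rangle$ normalizes $B'$.

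Let $x\models r|M$. Every element of $B$ has the form $\beta^{-1}\beta'$ with $\beta,\beta'\models e_B|Mx$. Hence $xBx^{-1}\le B'$. Since $x\in\langle p\rangle$, it follows that $B\le B'$.

Finally, $e=re_{B'}$ concentrates on $\langle p\rangle$ and is fixed by $\langle p\rangle$. So $e$ is a group generic with stabilizer $\langle p\rangle$. ∎

## 4. Definability of the generated subgroups

A *chart* for $p\in\widehat X$ is a definable set $Y\subseteq\mathcal O^n\times X$ with the following property. For every model $M$ over which $Y$ is defined and every $b\models\mathfrak g_n|M$, the fibre $Y_b$ is finite and nonempty, and all its points realize $p|M$. Charts for $p,q\in\widehat G$ yield charts for $pq$ and $p^{-1}$, uniformly. The next lemma is a variant of results in [HL, §8.2].

**Lemma 4.1.**

(a) Let $b\models\mathfrak g_n|M$ and $x\in\operatorname{acl}(Mb)$. The stably dominated extension of $\operatorname{tp}(x/M)$ has a chart belonging to a $\emptyset$-definable family all of whose members are charts.

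(b) If $(Y_s)$ is a definable family of charts for types $p_s\in\widehat G$, then the groups $\operatorname{Stab}(p_s)$ form a definable family.

*Proof.* (a) Write $x=f(b,y)$, where $f$ is $M$-definable and $y$ is a simple root of a polynomial $P(b,\cdot)$ over $M$. Let $\varphi(b,\cdot)$ isolate $\operatorname{tp}(y/Mb)$. Its number of solutions is the degree $l$ of $y$ over the henselization $M(b)^h$.

The field $M(b)$ is defectless by the generalized stability theorem [Ku], and its value group is divisible. So the residue field of $M(b,y)$ has degree $l$ over $k(M)(\operatorname{res}b)$. Choose generators $\operatorname{res}r(b,y)$ for it, with $r$ a tuple of rational functions over $M$. Let $W$ be the locus of $(\operatorname{res}b,\operatorname{res}r(b,y))$ over $k(M)$.

Now let the parameters of $f,P,\varphi,r,W$ vary, subject to these first-order conditions:

- $W$ is irreducible, and its projection to $\mathbb A^n$ is dominant and generically finite of degree $l$.
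- For generic $b$, the formula $\varphi(b,\cdot)$ has exactly $l$ solutions $y$. Each is a simple root of $P(b,\cdot)$ at which $f$ and $r$ are defined, $r$ is integral, and $(\operatorname{res}b,\operatorname{res}r(b,y))\in W$.

For any such parameters in a model $M'$, each solution $y$ generates a residue extension of degree at least $l$ over $M'(b)$. Being separable, it has at least $l$ conjugates over $M'(b)^h$. So all solutions have the same type over $M'b$, and their images under $f$ define a chart.

(b) Consider the constructible set
$$\{(\operatorname{res}b,\operatorname{res}b'):\exists x\ \ (b,x)\in Y_s,\ (b',gx)\in Y_s\}\subseteq k^n\times k^n.$$
Let $M$ contain $s$ and $g$. Then $gp_s=p_s$ if and only if this set has a point whose two components are each generic over $k(M)$. Equivalently, some irreducible component of its closure dominates both factors. This is a definable condition on $(s,g)$. ∎

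Call a family of subsets of $G$ *symmetric* if it is closed under inversion and two-sided translation.

**Proposition 4.2.** Let $\mathcal X$ be a symmetric definable family of subsets of $G$, with $G$ and $\mathcal X$ defined over a model $M_0$. Suppose that every stably dominated type on a finite product of members of $\mathcal X$ is tame. Then there is an $M_0$-definable normal subgroup $N$ such that:

1. $N$ is the directed union of a definable family of connected stably dominated subgroups, each contained in a finite product of members of $\mathcal X$;
2. $N$ is tame;
3. every member of $\mathcal X$ has $\Gamma$-internal image in $G/N$.

*Proof.* An *$\mathcal X$-type* is a stably dominated type on a member of $\mathcal X$. Let $\mathcal H$ consist of the groups $\langle p_1,\dots,p_n\rangle$ with all $p_i$ being $\mathcal X$-types. This is a directed, conjugation-invariant family of connected stably dominated groups. By Lemma 3.2, the generic of each $H\in\mathcal H$ concentrates on a finite product $Y$ of members of $\mathcal X$, and then $H\subseteq YY^{-1}$. Put $N=\bigcup\mathcal H$.

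*Step 1: each $H=\langle p_1,\dots,p_n\rangle$ is generated by at most $d$ of the $p_i$.* Let $\theta$ be dominating for $H$. The closed connected groups $\langle\theta_*p_i\rangle$ generate $\bar H$, so by dimension at most $d$ of them do. Apply $(\dagger)$.

*Step 2: each $H_0\in\mathcal H$ lies in a member of $\mathcal H$ generated by $\mathcal X$-types as in Lemma 4.1(a).* Choose $H=\langle p_1,\dots,p_n\rangle\supseteq H_0$ in $\mathcal H$ of maximal dimension. Let $\theta:H_1\to\bar H$ be dominating, with $H_1\supseteq H$ definable. After left translations, we may assume $p_i\vdash X_i\cap H$ with $X_i\in\mathcal X$.

Let $\alpha_i\models\theta_*p_i|M$, and lift a transcendence basis of $\alpha_i$ over $k(M)$ to a tuple $b_i$ in $\mathcal O$. The model $\operatorname{acl}(Mb_i)$ contains $\alpha_i$, so it contains some $x_i\in X_i\cap H_1$ with $\theta(x_i)=\alpha_i$. Let $p_i'$ be the stably dominated extension of $\operatorname{tp}(x_i/M)$.

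The groups $H'=\langle p_1',\dots,p_n'\rangle$ and $H''=\langle p_1,\dots,p_n,p_1',\dots,p_n'\rangle$ lie in $H_1$ and map onto $\bar H$. By maximality of $\dim H$, the map $\theta$ is dominating for $H''$. Two applications of $(\dagger)$ give $H=H''=H'$.

*Step 3: compactness.* Let the $p_i'$ vary in the families of Lemma 4.1(a), keeping only $\mathcal X$-types. By Lemma 3.2, the generics of the resulting groups have a definable family of charts. By Lemma 4.1(b), the groups form an $M_0$-definable subfamily of $\mathcal H$.

So for each $d$-tuple of $\mathcal X$-types there is an $M_0$-definable family $\mathcal F\subseteq\mathcal H$ such that all the $p_i^{-1}p_i$ concentrate on a single member of $\mathcal F$. For fixed $\mathcal F$, this is a relatively definable condition on the tuple. By (F3), finitely many families suffice. By Step 1, their union $\mathcal F$ is cofinal in $\mathcal H$. Hence $N=\bigcup\mathcal F$ is $M_0$-definable, and (1) holds.

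Let $p\in\widehat N$. Arbitrarily long finite Morley sequences of $p$ lie in single members of $\mathcal F$. By generic stability, $p$ concentrates on a member of $\mathcal F$. So $p$ is tame by hypothesis, proving (2). Each $\mathcal X$-type concentrates on a coset of $N$, so (3) follows from Lemma 2.1(a) and (F4). ∎

Taking $\mathcal X=\{G\}$ gives:

**Corollary 4.3.** A tame group $G$ has a definable limit stably dominated subgroup $G^{sd}$, invariant under all definable automorphisms, such that $G/G^{sd}$ is $\Gamma$-internal.

## 5. The purely imaginary part

For a lattice $\Lambda$ and $\gamma=v(c)$, write $\gamma\Lambda=c\Lambda$. Define a metric on $S_m$ by
$$\operatorname{dist}(\Lambda,\Lambda')=\min\{\gamma\ge0:\gamma\Lambda\subseteq\Lambda',\ \gamma\Lambda'\subseteq\Lambda\}.$$
Let $X$ be a definable set, embedded in the geometric sorts. For $x\in X$, let $F(x)\in K^n$ be its tuple of field coordinates, and $\Lambda(x)\in S_m$ the direct sum of the lattices occurring in $x$. The map $(F,\Lambda)$ has stable fibres. A *ball of radius $r$* in $X$ is a set
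$$\{x\in X:F(x)=c,\ \operatorname{dist}(\Lambda(x),\Lambda_0)\le r\},\qquad(c,\Lambda_0)\in K^n\times S_m.$$
Balls are purely imaginary. By (F2), every stably dominated type on a purely imaginary subset of $X$ concentrates on a ball.

For $\varepsilon>0$ in $\Gamma$, call $X$ *$\varepsilon$-small* if it is covered by finitely many balls of radius $n\varepsilon$, for some $n\in\mathbb N$.

**Lemma 5.1.** The following sets are $\varepsilon$-small:

(a) finite Cartesian products of $\varepsilon$-small sets;

(b) images of $\varepsilon$-small sets under definable finite-valued correspondences;

(c) the set of codes of a definable family of subsets of an $\varepsilon$-small set.

In particular, smallness does not depend on the embedding. A set that is $\varepsilon$-small for every $\varepsilon>0$ is stable.

*Proof.* Let $Y$ be a set as in (a), (b) or (c). Choose $M$ containing all the data, including the covering balls, such that the convex hull $\Delta$ of $\mathbb Z\varepsilon$ is a proper subgroup of $\Gamma(M)$. Let $w$ be the coarsening of $v$ on $M$ by $\Delta$. Take a saturated elementary extension $(M^*,v,w)$ of larger cardinality; as usual, assuming that one exists is harmless by absoluteness.

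Let $k_w$ be the residue field of $(M^*,w)\models\mathrm{ACVF}$. Let $\Sigma$ be the group of automorphisms of $(M^*,w)$ fixing $M\cup k_w$ pointwise. The ring $\mathcal O_v$ is the preimage of a subring of $k_w$, so $\Sigma$ preserves $v$. For $0<\delta\in\Delta$ we have $\mathfrak m_w\subseteq\delta\mathcal O_v$, so $\Sigma$ fixes $\mathcal O_v/\delta\mathcal O_v$ pointwise.

After linear changes of coordinates over $M$, each imaginary coordinate of a point of one of the given small sets is a union of cosets of $\delta\mathcal O_v^j$ in $\mathcal O_v^j$, for some such $\delta$. The field coordinates lie in $M$. So $\Sigma$ fixes the given small sets pointwise, and every $y\in Y(M^*)$ has finite $\Sigma$-orbit.

Consider $(F(y),\mathcal O_w\Lambda(y))$ as an imaginary of $(M^*,w)$. It has finite $\Sigma$-orbit and $k_w$ is stably embedded, so it is algebraic over $M\cup k_w$ [CH, Appendix]. It therefore lies in an $M$-definable stable set of $(M^*,w)$. By (F1) it is defined over $M$.

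By saturation, these pairs take only finitely many values. Thus there are finitely many $(c_j,\Lambda_j)$ over $M$ such that each $y\in Y(M)$ satisfies $F(y)=c_j$ and $\operatorname{dist}(\Lambda(y),\Lambda_j)\in\Delta$ for some $j$. The distances to the nearest such centre form a subset of $\Delta$ definable in $(M,v)$. By o-minimality of $\Gamma$, this set is bounded by an element of $\Delta$. So $Y$ is $\varepsilon$-small.

For the last assertion, let $X$ be $M$-definable and take $\varepsilon$ below every positive element of $\Gamma(M)$. Two points of $X(M)$ in a ball of radius $n\varepsilon$ have the same image under $(F,\Lambda)$. So this map has finite image, and $X$ is stable. ∎

Call a group *abelian-by-stable* if it has a definable abelian normal subgroup with stable quotient. Such groups are tame by Proposition 3.4.

**Lemma 5.2.** Let $(\mathcal Y_\varepsilon)_{\varepsilon>0}$ be families of subsets of $G$, uniformly definable over $M$ and increasing with $\varepsilon$. Suppose each member of $\mathcal Y_\varepsilon$ is $\varepsilon$-small. Then there are $\varepsilon>0$ in $\Gamma(M)$ and an $M$-definable abelian-by-stable $B\trianglelefteq G$ such that every stably dominated type on a member of $\mathcal Y_\varepsilon$ concentrates on a coset of $B$.

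*Proof.* By Lemma 5.1 we may assume that each $\mathcal Y_\varepsilon$ is symmetric. Let $Q_\varepsilon$ be the set of types $pp^{-1}$ with $p$ a $\mathcal Y_\varepsilon$-type. It contains the types $p^{-1}p$ and is closed under conjugation.

*Claim. All types in $Q_\varepsilon$ concentrate on a single $\varepsilon$-small set $X_\varepsilon$.*

Given $\mathcal Y_\varepsilon$-types $p_1,\dots,p_s$, put
$$z_1=p_1,\qquad z_{i+1}=z_iz_i^{-1}p_{i+1}.$$
By Lemma 3.3, $z_s$ concentrates on a product $Y$ of at most $d$ members of $\mathcal Y_\varepsilon$. Let $M'$ be a model over which $Y$ and the $p_i$ are defined.

Each $z_i$ is a left factor of $z_s$. If $x,x'\models z_i|M'$ and $y$ realizes the complementary factor over $M'xx'$, then $xy,x'y\in Y$. Hence $xx'^{-1}\in YY^{-1}$, and in particular $z_iz_i^{-1}\vdash YY^{-1}$.

Now take $g\models z_iz_i^{-1}|M'$ and $a,a'\models p_{i+1}|M'g$. Both $ga$ and $ga'$ realize $z_{i+1}|M'$, so $gaa'^{-1}g^{-1}\in YY^{-1}$. It follows that every $p_ip_i^{-1}$ concentrates on $(YY^{-1})^3$.

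So any finitely many types in $Q_\varepsilon$ concentrate on one product of at most $6d$ members of $\mathcal Y_\varepsilon$. By Lemma 5.1 and compactness, there are $l,n$ such that each of these products is covered by $l$ balls of radius $n\varepsilon$. Take a maximal subset of $Q_\varepsilon$ no two of whose members concentrate on a common ball of radius $n\varepsilon$. It has at most $l$ elements. Choose a ball of radius $n\varepsilon$ for each, and triple the radii. The union of the resulting balls proves the claim.

Define
$$Z_\varepsilon=\{g\in G:q\vdash C_G(g)\text{ for all }q\in Q_\varepsilon\},\qquad Z=\bigcup_{\varepsilon>0}Z_\varepsilon,\qquad B_\varepsilon=C_G(Z_\varepsilon).$$
These are normal subgroups, uniformly definable by (F3). As $\varepsilon$ decreases, $Z_\varepsilon$ increases and $B_\varepsilon$ decreases. By Lemma 3.1, every $q\in Q_\varepsilon$ concentrates on $B_\varepsilon$.

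Let $D_g\subseteq X_\varepsilon^2$ be the intersection of $X_\varepsilon^2$ with the graph of conjugation by $g$. If $D_g=D_h$, then conjugation by $g$ and by $h$ agree on every type in $Q_\varepsilon$, so $h^{-1}g\in Z_\varepsilon$. Thus $G/Z$ is a definable image of the set of codes of the $D_g$. By Lemma 5.1, $G/Z$ is $\varepsilon$-small for every $\varepsilon$, hence stable.

It remains to find $\varepsilon$ with $B_\varepsilon\cap Z$ abelian. This is an $M$-definable condition, so $\varepsilon$ can then be taken in $M$. Suppose there is none. Inductively choose $\varepsilon_1>\varepsilon_2>\cdots$ and non-commuting elements
$$x_i,y_i\in B_{\varepsilon_i}\cap Z_{\varepsilon_{i+1}}.$$
Elements with different indices commute. So, for finite $J$, the element $y_i$ commutes with $\prod_{j\in J}x_j$ exactly when $i\notin J$. This contradicts NIP. ∎

The next lemma is the induction step.

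**Lemma 5.3.** Let $N\trianglelefteq G$ and $r\ge0$ be defined over $M$. Suppose every ball in $G$ of radius less than $r$ has $\Gamma$-internal image in $G/N$. Then there are $\varepsilon>0$ in $\Gamma(M)$ and an $M$-definable normal subgroup $N'\supseteq N$ such that $N'/N$ is abelian-by-stable and every ball of radius $r+\varepsilon$ has $\Gamma$-internal image in $G/N'$.

*Proof.* If $r=0$, apply Lemma 5.2 in $G/N$ to the images of balls of radius at most $\varepsilon$. Then use Lemma 2.1(a) and (F4).

Suppose $r>0$. For $t=(c,\Lambda_0,\varepsilon)$ with $0<\varepsilon\le r$, let $X_t$ be the ball with centre $(c,\Lambda_0)$ and radius $r+\varepsilon$. For $x\in X_t$ put
$$\tau_t(x)=\bigl(\Lambda(x)+(2\varepsilon)\Lambda_0\bigr)\cap(-2\varepsilon)\Lambda_0.$$
In a basis diagonalizing both lattices, this truncates the exponents of $\Lambda(x)$ relative to $\Lambda_0$ to the interval $[-2\varepsilon,2\varepsilon]$. Hence
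$$\operatorname{dist}(\tau_t(x),\Lambda_0)\le2\varepsilon,\qquad\operatorname{dist}(\tau_t(x),\Lambda(x))\le r-\varepsilon.$$
Each fibre of $\tau_t$ therefore has $\Gamma$-internal image in $G/N$. By (F4), the image $\bar x$ of $x$ lies in $\operatorname{acl}(M,t,\tau_t(x),\Gamma)$.

By compactness there is one formula $\psi(\bar x;t,\Lambda',\gamma)$ over $M$, always with finitely many solutions in $\bar x$, such that each $x\in X_t$ satisfies $\psi(\bar x;t,\tau_t(x),\gamma)$ for some tuple $\gamma$ in $\Gamma$. By Lemma 5.1, the sets
$$Y_{t,\gamma}=\{\bar x\in G/N:\exists\Lambda'\ \ \operatorname{dist}(\Lambda',\Lambda_0)\le2\varepsilon\ \wedge\ \psi(\bar x;t,\Lambda',\gamma)\}$$
are $\varepsilon$-small.

A stably dominated type on the image of $X_t$ lifts to $\{(\bar x,\gamma):\bar x\in Y_{t,\gamma}\}$, and $\gamma$ is constant on the lift. So the type concentrates on a single $Y_{t,\gamma}$. Apply Lemma 5.2 in $G/N$, with $\mathcal Y_\delta$ the family of those $Y_{t,\gamma}$ for which $\varepsilon\le\delta$. Conclude as in the case $r=0$. ∎

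**Theorem 5.4.** Every stably dominated type on a finite product of two-sided translates of balls in $G$ and their inverses is tame.

*Proof.* Let $P(s)$ be this assertion for balls of radius at most $s$. By Lemma 3.2(3) and (F3), $P(s)$ is a conjunction of first-order conditions on $s$ and the parameters defining $G$. Every completion of ACVF has a model $M$ with value group $\mathbb R$. So it suffices to prove $P(s)$ for real $s$, when $G$ is defined over such an $M$.

Let $r$ be the supremum of the reals $s\ge0$ satisfying $P(s)$, or $0$ if there are none. Suppose $r$ is finite. By elementarity, $P(s)$ holds for all $s\in\Gamma$ with $0\le s<r$.

If $r>0$, apply Proposition 4.2 to the symmetric family generated by the balls of radius less than $r$. It gives a tame $M$-definable $N\trianglelefteq G$ satisfying the hypothesis of Lemma 5.3. If $r=0$, take $N=1$.

Lemma 5.3 now gives a real $\varepsilon>0$ and a subgroup $N'$, which is tame by Proposition 3.4. Every product set occurring in $P(r+\varepsilon)$ has $\Gamma$-internal image in $G/N'$. A stably dominated type on it therefore concentrates on a coset of $N'$, and so is tame. Thus $P(r+\varepsilon)$ holds, a contradiction. ∎

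**Corollary 5.5.** Purely imaginary groups are tame. Every definable group $G$ has a definable, purely imaginary normal subgroup $N$ such that all purely imaginary subsets of $G/N$ are $\Gamma$-internal.

*Proof.* The first assertion is immediate from Theorem 5.4. For the second, apply Proposition 4.2 to the symmetric family generated by all balls. The resulting $N$ is a directed union of a definable family of purely imaginary sets. Their images under $F$ are finite, of bounded size by uniform finiteness in $K$. By directedness, $F(N)$ is finite.

A purely imaginary subset of $G/N$ thus has purely imaginary preimage. Each stably dominated type on that preimage concentrates on a ball, hence on a coset of $N$. Apply Lemma 2.1(a) and (F4). ∎

Call a subgroup of $\mathrm{GL}_n(K)$ *bounded* if the valuations of its entries are bounded below.

**Corollary 5.6.** Bounded definable subgroups of $\mathrm{GL}_n(K)$ are tame.

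*Proof.* Such a group $L$ preserves a lattice. By transfer, it suffices to check this in a spherically complete model with value group $\mathbb R$. There $z\mapsto\inf_{g\in L}v(gz)$ is an invariant norm, and its unit ball is a lattice. So we need only treat $\mathrm{GL}_n(\mathcal O)$.

By quantifier elimination, a stably dominated type on a power of $\mathcal O$ is determined by the generic valuations of polynomials over $\mathcal O$. It is therefore determined by its reductions modulo $\gamma\mathcal O$, for all $\gamma>0$. The groups $\mathrm{GL}_n(\mathcal O/\gamma\mathcal O)$ are purely imaginary, so Lemma 3.2(3) holds in all of them with $d=n^2$. Hence it holds in $\mathrm{GL}_n(\mathcal O)$. ∎

## 6. Linearization

**Proposition 6.1.** Every definable group $G$ has a definable homomorphism to some $\mathrm{GL}_n(K)$ whose kernel consists of elements with purely imaginary conjugacy class.

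*Proof.* Let $m=\dim_KG$; we may assume $m>0$. Topologize $G$ using the valuation topology on $K$ and the discrete topology on the other geometric sorts. Call $x\in G$ *generic* over $B\supseteq M$ if $\dim_K(x/B)=m$.

*Local structure.* Let $x=(c,s)$ be generic over $B$, with $c$ its field part. Let $V$ be the locus of $c$ over $E=\operatorname{acl}(B)\cap K$. By Lemma 2.2, adding parameters from $S_n$ and $T_n$ to $B$ does not change $E$. By quantifier elimination, the boundary of a definable subset of $V(K)$ is not Zariski dense. If the subset is defined over such an enlargement of $B$, the Zariski closure of its boundary is defined over $E$, and so omits $c$.

It follows that near $x$ the set $G$ coincides with $V(K)\times\{s\}$, and $V$ is smooth at $c$. It also follows that $B$-definable functions to $S_n$ or $T_n$ are constant near $x$: add their value at $x$ to $B$. A $B$-definable function $f$ to $K$ is continuous at $x$, by the same argument applied to $f\bmod\gamma\mathcal O$ for each $\gamma$.

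Let $\mathcal N_x$ be the henselization of the local ring of $V_K$ at $c$, viewed as a ring of germs of functions. Let $\mathcal A_x$ be its perfect closure, with $\mathcal A_x=\mathcal N_x$ in characteristic $0$. For $f$ as above, some Frobenius power of $f(x)$ is separable over $E(c)$. By continuity and the implicit function theorem, the germ of $f$ lies in $\mathcal A_x$.

If $y$ is generic over $Mx$, then $x$ and $y$ are each generic over $M\cup\{yx^{-1}\}$. So left translation by $yx^{-1}$ is a homeomorphism of germs identifying $\mathcal A_x$ with $\mathcal A_y$. The same holds for right translation. Passing through a third point, it holds for any two points generic over $M$.

Fix $x$ generic over $M$, and put
$$\kappa_g(u)=xgx^{-1}ug^{-1}\qquad(g\in G).$$
This is an action of $G$ fixing $x$. For $y$ generic over $Mxg$, the map $\kappa_g$ is a composite of translations through the generic points $x,\ y,\ yg^{-1},\ x$. So $G$ acts on the germ at $x$ and on $\mathcal A_x$.

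*Jets.* Choose étale coordinates $t_1,\dots,t_m$ vanishing at $x$. The functions $t_i\circ\kappa_g$ form a definable family, so they have bounded degree over $K(t)$. Hence there is one power $\ell$ of the characteristic exponent such that all their $\ell$-th powers are separable over $K(t)$. Since $\mathcal N_x$ is normal, these powers lie in $\mathcal N_x$. Thus the $G$-invariant space
$$W=\operatorname{span}_K\{t_i\circ\kappa_g:i\le m,\ g\in G\}$$
is contained in $K[[t_1^{1/\ell},\dots,t_m^{1/\ell}]]$.

A germ $f\in W$ has order at least $j$ if and only if, for some $\gamma$, we have $v(f)\ge\gamma+j\min_iv(t_i)$ near $x$. This is a definable condition in families. Put
$$W_j=\{f\in W:\operatorname{ord}(f\circ\kappa_g)\ge j\text{ for all }g\in G\}.$$
Each $t_i\circ\kappa_g$ has order at least $1/\ell$. So $W_j$ contains every $f\in W$ of order at least $j\ell$, and $W/W_j$ is finite-dimensional. The representation of $G$ on $W/W_j$ is definable, because membership in $W_j$ is a definable condition on linear combinations of fixed length.

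The kernels of these representations decrease. Their intersection is the definable group $Z=\{g:\kappa_g\text{ is the identity near }x\}$. By saturation, one of the kernels equals $Z$. An element of $Z$ centralizes $x^{-1}U$ for a neighbourhood $U$ of $x$. Its centralizer therefore has $\dim_K$ equal to $m$, and its conjugacy class is purely imaginary. ∎

**Corollary 6.2.** Every definable group has a definable homomorphism to some $\mathrm{GL}_n(K)$ with tame kernel.

*Proof.* By Corollary 5.5 and Proposition 3.4, we may assume that purely imaginary subsets of $G$ are $\Gamma$-internal. Let $Z$ be the kernel from Proposition 6.1, and let $p\in\widehat Z$. For $g\in Z$, the map $x\mapsto xgx^{-1}$ has $\Gamma$-internal image, so it is constant on $p$. Thus $p^{-1}p\vdash C_Z(g)$. By Lemma 3.1, $p$ concentrates on a coset of the centre of $Z$, and so is tame. ∎

## 7. Proofs of the main results

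Give each adjoint semisimple group $S$ its Chevalley structure over $\mathcal O$, with split maximal torus $T$. We need two classical facts.

- **Tits' theorem** [Pr]. If $S$ is simple, every proper open definable subgroup of $S(K)$ is bounded.
- **Cartan decomposition** [IM]. We have $S(K)=S(\mathcal O)T(K)S(\mathcal O)$.

The first holds over real-valued algebraically closed fields. The second holds over complete discretely valued fields, hence over their algebraic closures. Both are first-order for each definable family, so they hold in $K$.

**Proof of Theorem A.** Let $G_1\le\mathrm{GL}_n(K)$ be the image of $G$ given by Corollary 6.2, and let $\mathbf G$ be its Zariski closure. Let $\prod_iS_i$ be the adjoint semisimple quotient of $\mathbf G^0$, with each $S_i$ simple. The kernel of this quotient is solvable on $K$-points, hence tame by Proposition 3.4.

The image $L$ of $G_1\cap\mathbf G^0(K)$ in $\prod_iS_i(K)$ is definable and Zariski dense, hence open. By Tits' theorem, its projection to each $S_i(K)$ is bounded or surjective. Let $S$ be the product of the factors for which it is surjective.

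The projection of $L$ to $S(K)$ is open. So it meets each simple factor in a nontrivial subgroup, which is normal in that factor by surjectivity. The groups $S_i(K)$ are abstractly simple, so $L$ projects onto $S(K)$.

Conjugation by $G_1$ permutes the $S_i$ by algebraic isomorphisms and preserves $L$, so it preserves $S$. We obtain a definable homomorphism
$$\rho:G\to\mathrm{Aut}(S)(K)$$
whose image contains $S(K)$. Its kernel $A$ is built by extensions from the tame kernel of Corollary 6.2, a solvable linear group, a bounded linear group and a finite group. So $A$ is tame by Corollary 5.6 and Proposition 3.4. Take $R=A^{sd}$, which is normal in $G$ by Corollary 4.3. ∎

**Proof of Theorem B.** The group $P=\rho^{-1}(S(\mathcal O))$ is an extension of a bounded linear group by $A$, so it is tame. Put $H=P^{sd}$.

Every automorphism of $S$ is an inner automorphism times one of finitely many diagram automorphisms, and these preserve $S(\mathcal O)$. By the Cartan decomposition,
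$$P\backslash G/P\cong S(\mathcal O)\backslash\rho(G)/S(\mathcal O)$$
is covered by finitely many images of $T(K)/T(\mathcal O)$, which is a power of $\Gamma$. So it is $\Gamma$-internal.

Hence each $p\in\widehat G$ concentrates on a single double coset $PgP$. Lift $p$ to $P\times P$ along $(x,y)\mapsto xgy$. Since $P/H$ is $\Gamma$-internal, the marginals of the lift concentrate on cosets $Hx_0$ and $y_0H$. Thus $p\vdash Hx_0gy_0H$. By Lemma 2.1(a) and (F4), $H\backslash G/H$ is $\Gamma$-internal. ∎

For the corollaries, recall that $\Gamma$-internal groups are locally isomorphic to powers of $(\Gamma,+)$, and hence abelian-by-finite [ES].

**Proof of Corollary C.** Suppose $R\trianglelefteq G$ is limit stably dominated and $G/R$ is $\Gamma$-internal. A cluster point of the generics of the directed family is an $R$-invariant global type. So the compact convex set of $R$-invariant Keisler measures on $G$ is nonempty. The amenable group $G/R$ acts on it and has a fixed point.

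Conversely, let $G$ be definably amenable, and suppose $S\ne1$ in Theorem A. Definable amenability passes to quotients and to definable subgroups of finite index. So there is an $S(K)$-invariant Keisler measure on the flag variety $\mathcal B(K)=\mathcal B(\mathcal O)$.

Its reduction to $\mathcal B(k)$ is $S(k)$-invariant, and so vanishes on proper subvarieties. Otherwise an irreducible one of positive measure and least dimension would have infinitely many translates with null pairwise intersections. Hence the set of points reducing into the big cell has measure $1$. A suitable element of $T(K)$ contracts this set into a single fibre of reduction, which has measure $0$. This is a contradiction. So $S=1$ and $G=A$. ∎

**Proof of Corollary D.** The group $G$ is not abelian-by-finite, so it is not $\Gamma$-internal. The subgroup $N$ of Corollary 5.5 is either $G$ or trivial.

Suppose $N=G$. Then some ball in $G$ is not $\Gamma$-internal. By (F3) and (F4), the radii of such balls form a definable set; let $r$ be its infimum. Lemma 5.3, applied to the trivial subgroup, gives a nontrivial abelian-by-stable normal subgroup. By simplicity, $G$ is stable. It is therefore a simple algebraic group over $k$.

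Suppose $N=1$. If the kernel in Proposition 6.1 were $G$, the proof of Corollary 6.2 would put each $p\in\widehat G$ in a coset of the trivial centre. Then $G$ would be $\Gamma$-internal. So $G$ is linear. Its Zariski closure is connected and not solvable, so by simplicity $G$ embeds as an open subgroup of $S_i(K)$ for an adjoint simple group $S_i$.

If this subgroup were bounded, it would preserve a lattice. Its intersections with the corresponding congruence subgroups would be nontrivial definable normal subgroups with trivial intersection, contradicting simplicity. By Tits' theorem, $G\cong S_i(K)$. ∎
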